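\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainlemma*}{Main Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A power rate in Tsirelson's theorem]{A power rate in Tsirelson's theorem about triple points for harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Tsirelson, the harmonic measures of three disjoint domains in $\R^{n+1}$ have no common part. We show that their overlap at scale $r$ is $O(r^{1/500})$, for arbitrary domains and in every dimension. In the plane we obtain the optimal bound $O(r^{3/2})$. We also prove that Tsirelson's theorem holds for all symmetric uniformly elliptic operators in divergence form if and only if $n=1$. For $n\geq2$ it holds, with the rate $r^{1/500}$, when the coefficients have small mean oscillation.
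\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following theorem, conjectured by Bishop \cite{Bi} and established by Tsirelson in 1997.

\begin{theorem}\cite{Ts}\label{teoT}
If $\omega_1,\omega_2,\omega_3$ are the harmonic measures of three disjoint domains in $\R^{n+1}$, then no nonzero measure $\mu\geq0$ satisfies $\mu\leq\omega_i$ for $i=1,2,3$. Equivalently, the three measures cannot be mutually absolutely continuous on a set of positive harmonic measure.
\end{theorem}

The case $n=1$ is due to Bishop \cite{Bi} and to Eremenko, Fuglede and Sodin \cite{EFS}. Tsirelson's argument is probabilistic, and Tolsa and Volberg \cite{TV} later found a proof by blowup. Azzam and Mourgoglou \cite{AM} remarked that this method can be adapted to elliptic operators with coefficients in VMO, and Mourgoglou and Puliatti \cite{MP} carried it over to caloric measure. All these statements are qualitative. Here we estimate how fast the three measures separate.

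Let $Q_0\subset\R^{n+1}$ be a closed cube, and let $\DD_k$ be the family of its closed dyadic subcubes of side $2^{-k}\ell(Q_0)$. We measure the overlap at this scale by the Hellinger sum
$$H_k=\sum_{Q\in\DD_k}\bigl(\omega_1(2Q)\,\omega_2(2Q)\,\omega_3(2Q)\bigr)^{1/3},$$
where $aQ$ is the cube concentric with $Q$ of side $a\,\ell(Q)$.

\begin{theorem}\label{teo1}
Let $\Omega_1,\Omega_2,\Omega_3\subset\R^{n+1}$ be arbitrary disjoint domains, and let $\omega_i$ be the harmonic measure of $\Omega_i$ with pole $p_i\notin 4Q_0$. Then, for all $k\geq0$,
\begin{itemize}
\item[(a)] $H_k\leq C(n)\,2^{-k/500}$ if $n\geq2$;
\item[(b)] $H_k\leq C\,2^{-3k/2}$ if $n=1$, with $C$ an absolute constant.
\end{itemize}
\end{theorem}

A measure $\mu$ lying below the three $\omega_i$ satisfies $\mu(Q_0)\leq H_k$ for all $k$, so Theorem \ref{teoT} follows. The exponent in (b) is optimal. Indeed, for three wedges of angle $2\pi/3$ with a common edge through $Q_0$, each of the roughly $2^{k(n-1)}$ cubes on the edge has $\omega_i(2Q)\approx2^{-k(n+1/2)}$, and so $H_k\gtrsim2^{-3k/2}$. Thus for $n\geq2$ the best exponent stays between two absolute constants. We have not determined it, and we do not know whether it equals $3/2$. The number $1/500$ is certainly not optimal.

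There is also a pointwise consequence, valid at all small scales.

\begin{corollary}\label{coro}
Let $0<\eta<3/500$ if $n\geq2$, and $0<\eta<9/2$ if $n=1$. For any three disjoint domains, at $\omega_1$-a.e.\ $\xi$ and for all sufficiently small $r$,
$$\omega_2(B(\xi,r))\,\omega_3(B(\xi,r))\leq r^{\eta}\,\omega_1(B(\xi,r))^2.$$
\end{corollary}

Next we replace the Laplacian by $\dv A\nabla$. We say that $A$ is $\Lambda$-elliptic if it is a measurable field of real symmetric matrices with $\Lambda^{-1}I\leq A\leq\Lambda I$.

\begin{theorem}\label{teo2}
Let $A$ be $\Lambda$-elliptic. Let $\omega_1,\omega_2,\omega_3$ be the elliptic measures of three disjoint bounded domains in $\R^{n+1}$, with poles outside $4Q_0$.
\begin{itemize}
\item[(a)] If $n\geq2$, there is $\delta_0=\delta_0(n,\Lambda)>0$ with the following property. If for every dyadic subcube $Q$ of $Q_0$ the mean oscillation of $A$ over $3Q$ is at most $\delta_0$, then $H_k\leq C(n,\Lambda)\,2^{-k/500}$.
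\item[(b)] If $n=1$, then $H_k\leq C(\Lambda)\,2^{-\kappa k}$ for some $\kappa=\kappa(\Lambda)>0$, with no further assumption on $A$.
\end{itemize}
\end{theorem}

One would like to remove the smallness assumption from (a). This is impossible: without it even the qualitative theorem is false, for any number of domains.

\begin{theorem}\label{teo3}
Let $n\geq2$ and $m\geq3$. There are disjoint bounded domains $\Omega_1,\dots,\Omega_m\subset\R^{n+1}$ with a common boundary $K$, a matrix $A$ which is $\Lambda$-elliptic for some $\Lambda$, and constants $d,C>0$, such that the elliptic measures satisfy
$$C^{-1}\,\HH^d|_K\leq\omega_i\leq C\,\HH^d|_K\qquad\mbox{for $i=1,\dots,m$.}$$
\end{theorem}

Theorem \ref{teo1}(a) is connected to recent work of Colbrook and Sadeghi \cite{CS} and of Badger and Jain \cite{BJ}, who showed that harmonic measure in $\R^{n+1}$ has Hausdorff dimension less than $n+e^{-2}$. Their theorems bound the lower local dimension. So they give information along a sequence of radii which depends on the point, and they do not estimate $H_k$. However, we borrow an idea from \cite[Section 3]{CS}: to integrate the area formula for touching paraboloids (see also \cite{Sa}) over the opening of the paraboloids. What is new in Lemma \ref{lemsob} is that this is done for a concave power of the Green function, and with a power weight.

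In the proof of Theorem \ref{teo3} we first prescribe the level sets and flow lines of a solution, and then read off the coefficients. David and Mayboroda \cite{DM} used this idea for a planar Cantor set, and Perstneva \cite{Pe} for planar snowflakes. Lakes of Wada with controlled geometry in dimension at least three have been built by Pankka and Wu \cite{PW}. We use a simpler construction of the same kind, and we do not need their results.

\section{Preliminary discussion}

Throughout, $N=n+1$. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on the fixed parameters of the statement at hand, and $a\approx b$ stands for $a\lesssim b\lesssim a$. Lebesgue measure is denoted by $|\cdot|$.

We use two standard facts. First, if $u\geq0$ is subharmonic near $5Q$ and $t>0$, then
\begin{equation}\label{eqmean}
\sup_{3Q}u^t\leq \frac{C(N,t)}{|Q|}\int_{5Q}u^t\,dx.
\end{equation}
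Second, let $N\geq3$ and let $G$ be the Green function of a domain with pole $p$, extended by zero. Then $0\leq G(x)\lesssim|x-p|^{2-N}$, and away from $p$ the function $G$ is a subsolution with $\dv A\nabla G=\omega^p$ in the sense of distributions. No regularity of the boundary is needed for this.

Accordingly, we consider triples $u_1,u_2,u_3\in L^2(3Q_0)$ of non-negative subsolutions in the interior of $3Q_0$ such that $u_iu_j=0$ a.e.\ for $i\neq j$. We call such triples \emph{admissible}. For a dyadic subcube $Q$ of $Q_0$ we put
$$m_i(Q)=\Bigl(\frac1{|3Q|}\int_{3Q}u_i^2\,dx\Bigr)^{1/2},\qquad g(Q)=\bigl(m_1(Q)\,m_2(Q)\,m_3(Q)\bigr)^{1/3}.$$
For the Green functions, testing with a bump function and using Caccioppoli's inequality gives $\omega_i(2Q)\lesssim\ell(Q)^{N-2}m_i(Q)$. Also $g(Q_0)\lesssim\ell(Q_0)^{2-N}$, because the poles lie outside $4Q_0$. Hence Theorem \ref{teo1}(a) is a consequence of the next estimate.

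\begin{mainlemma*}
Let $\gamma_0=17/8320>1/500$. For every admissible triple of subharmonic functions and every $k\geq0$,
\begin{equation}\label{eqmain}
\sum_{Q\in\DD_k}\ell(Q)^{N-2}g(Q)\leq C(N)\,2^{-k\gamma_0}\,\ell(Q_0)^{N-2}g(Q_0).
\end{equation}
\end{mainlemma*}

The general plan goes back to Bishop \cite{Bi}. Disjointness forces $g(Q)$ to be small for every $Q$, while a single Green function cannot be so small on cubes carrying much of its harmonic measure. We will need both statements with explicit exponents that do not depend on $N$. Roughly speaking, the second one applies to functions vanishing to an order larger than $4/3$. The classical bound of Friedland and Hayman \cite{FH} for three domains gives exactly the order $4/3$, so we first improve it to $11/8$.

\section{Proof of the power estimates}

\subsection{Preliminary lemmas}

We fix the exponents
$$\alpha=\frac{25}{52},\qquad q=\frac{37}{20},\qquad t=\alpha q=\frac{185}{208}.$$
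The point of the first lemma is that $\alpha<1/2$.

\begin{lemma}\label{lemsob}
If $u$ is subharmonic in $B(0,2)\subset\R^N$ and $0\leq u\leq1$, then $u^\alpha\in W^{1,q}(B(0,1))$ and
$$\int_{B(0,1)}|\nabla (u^\alpha)|^q\,dx\leq C(N).$$
\end{lemma}

\begin{proof}
Write $B=B(0,2)$. The function equal to $\max(u,|x|^2-1)$ in $B$ and to $|x|^2-1$ elsewhere is subharmonic in $\R^N$, and it coincides with $u$ in $B(0,1)$. Mollify it with a radial kernel at a scale $\ve<1/2$, add $\ve$, and call the result $U$. Then $U$ is smooth, positive and subharmonic, and for $|x|\geq2$ we have $U(x)=|x|^2+\mathrm{const}\geq1$. By weak compactness, it is enough to bound $\int_B|\nabla (U^\alpha)|^q$ independently of $\ve$.

Put
$$v=U^{2\alpha},\qquad W=\frac{|\nabla v|^2}{v}=4|\nabla (U^\alpha)|^2,\qquad b=\frac{1-2\alpha}{2\alpha}=\frac1{25}.$$
Since $\Delta U\geq0$, we have $\Delta v\geq-bW$. Also, $|\nabla v(y)|\leq2|y|$ for $|y|\geq2$.

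Let $0<s<1/2$ and $|x|<2-4s$. As $v$ grows subquadratically, the function $v(y)-|x-y|^2/(2s)$ attains its maximum at some point $y$. At this point,
$$x=y-s\nabla v(y),\qquad I-sD^2v(y)\geq0,\qquad v(y)-\frac s2\,|\nabla v(y)|^2\geq v(x)>0.$$
The first relation forces $y\in B$, since otherwise $|x|\geq(1-2s)|y|\geq2-4s$. The third one gives $sW(y)\leq2$. The second one and the inequality $1+z\leq e^z$, applied to the eigenvalues, yield
$$0\leq\det(I-sD^2v(y))\leq e^{-s\Delta v(y)}\leq e^{bsW(y)}.$$
By the area formula for the map $y\mapsto y-s\nabla v(y)$,
$$(1-2s)^N|B|\leq\int_{B\cap\{sW\leq2\}}e^{bsW}\,dy.$$
Let $\Psi(\tau)=1-e^{b\tau}$ for $0\leq\tau\leq2$, and $\Psi(\tau)=1$ for $\tau>2$. Using also that $\Psi\leq1$, we obtain
\begin{equation}\label{eqPsi}
\int_B\Psi(sW)\,dy\leq|B|\min(2Ns,1)\qquad\mbox{for all $s>0$.}
\end{equation}

Let $\theta=1-q/2=3/40$. We multiply \eqref{eqPsi} by $s^{\theta-2}$ and integrate over $(0,\infty)$. Fubini's theorem applies because $W$ is bounded in $B$ and $|\Psi(\tau)|\lesssim\min(\tau,1)$. We get
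$$c_0\int_BW^{q/2}\,dy\leq C(N),\qquad c_0=\int_0^\infty\Psi(\tau)\,\tau^{\theta-2}\,d\tau.$$
It remains to see that $c_0>0$. As $e^z-1\leq z+z^2$ for $0\leq z\leq1$,
\begin{align*}
2^{1-\theta}c_0&=\frac1{1-\theta}-\int_0^1(e^{2b\tau}-1)\,\tau^{\theta-2}\,d\tau\\
&\geq\frac1{1-\theta}-\frac{2b}\theta-4b^2=\frac{40}{37}-\frac{16}{15}-\frac4{625}>0.\qedhere
\end{align*}
\end{proof}

Let $\Gamma_s$ be the centered Gaussian density with covariance $sI$, and write $\Gamma=\Gamma_1$. Let $\Phi(a)$ be the standard Gaussian measure of $(a,\infty)\subset\R$. Let $\lambda(a)$ be the first Dirichlet eigenvalue of $-\vphi''+x\vphi'$ on $(a,\infty)$, which is nondecreasing in $a$. We need two known results.

Ehrhard's inequality \cite{Eh} says that if $f\in W^{1,2}(\Gamma\,dx)$ and $\{f\neq0\}$ has Gaussian measure $\Phi(a)$, then $\int|\nabla f|^2\,\Gamma\geq\lambda(a)\int f^2\,\Gamma$.

By Brascamp and Lieb \cite[Section 6]{BL}, the first Dirichlet eigenvalue of a Schr\"odinger operator with convex potential is convex under Minkowski combinations of convex domains. Our operator is conjugate to $-d^2/dx^2+x^2/4-1/2$, so $\lambda$ is a convex function.

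\begin{lemma}\label{lemgauss}
If $f_1,f_2,f_3\in W^{1,2}(\R^N,\Gamma\,dx)$ are nonzero and $f_if_j=0$ a.e.\ for $i\neq j$, then
$$\sum_{i=1}^3\frac{\int|\nabla f_i|^2\,\Gamma\,dx}{\int f_i^2\,\Gamma\,dx}\geq\frac{33}8.$$
\end{lemma}

\begin{proof}
Let $\Phi(a_i)$ be the Gaussian measure of $\{f_i\neq0\}$. By the results just quoted, the sum is at least $3\lambda\bigl((a_1+a_2+a_3)/3\bigr)$.

We minimize $a_1+a_2+a_3$ subject to $\sum_i\Phi(a_i)\leq1$. The constraint implies that $a_i+a_j>0$ for $i\neq j$. Hence the sublevel sets of the sum are compact, and the minimum is attained. At a minimum the constraint is an equality and, by Lagrange multipliers, $|a_1|=|a_2|=|a_3|$. So the three numbers are equal, and $\Phi(a_i)=1/3$. For $a=3/7$ we have
$$\Phi(a)\geq\frac12-\frac1{\sqrt{2\pi}}\Bigl(a-\frac{a^3}6+\frac{a^5}{40}\Bigr)>0.334.$$
Therefore it suffices to show that $\lambda(3/7)\geq11/8$.

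For $x>3/7$ put $y=x-3/7$, $z=y+28/15$, and $\vphi=y\,z^{2/5}>0$. A direct computation gives
$$\frac{-\vphi''+x\vphi'}{\vphi}=\frac75-\frac{11}{75\,z}+\frac6{25\,z^2}\geq\frac75-\frac{121}{5400}>\frac{11}8.$$
The existence of this positive supersolution implies that $\lambda(3/7)\geq11/8$.
\end{proof}

\subsection{Proof of the Main Lemma}\label{submain}

By homogeneity we may assume that $\ell(Q_0)=1$ and $m_i(Q_0)=1$ for all $i$. Then $u_i\lesssim1$ in $\frac52Q_0$. Covering $2Q_0$ by balls, we infer from Lemma \ref{lemsob} that
\begin{equation}\label{eqsob}
\int_{2Q_0}|\nabla (u_i^\alpha)|^q\,dx\lesssim1.
\end{equation}
The estimate \eqref{eqmain} is trivial for $k\leq1$. So let $k\geq2$ and $r=2^{-k}$.

First we claim that
\begin{equation}\label{eqpoint}
g(Q)\lesssim r^{11/8}\qquad\mbox{for all $Q\in\DD_k$.}
\end{equation}
The argument is the heat kernel version of the Alt--Caffarelli--Friedman one; compare \cite[Chapter 12]{CaS}. Take a smooth cutoff $0\leq\chi\leq1$, equal to $1$ on $2Q_0$ and supported in $\frac94Q_0$. Let $f_i=\chi u_i$, which we may assume to be nonzero. Translate so that $Q$ is centered at the origin, and set
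$$w_i(s)=\int f_i^2\,\Gamma_s\,dx,\qquad\lambda_i(s)=\frac s{w_i(s)}\int|\nabla f_i|^2\,\Gamma_s\,dx.$$
By Lemma \ref{lemgauss} and scaling, $\sum_i\lambda_i(s)\geq33/8$.

Since $u_i$ is a subsolution, $\int\nabla u_i\cdot\nabla(\chi^2u_i\Gamma_s)\leq0$. Expanding this inequality,
$$w_i'(s)=-\int f_i\,\nabla f_i\cdot\nabla\Gamma_s\geq\int|\nabla f_i|^2\,\Gamma_s-\int u_i^2\bigl(|\nabla\chi|^2\Gamma_s+\chi\nabla\chi\cdot\nabla\Gamma_s\bigr).$$
The last integral is $O(e^{-c/s})$, because $\nabla\chi$ vanishes in $B(0,1/2)$. Thus $\widetilde w_i(s)=w_i(s)+s^6$ satisfies
$$s\,\widetilde w_i'(s)\geq\min(\lambda_i(s),5)\,\widetilde w_i(s)\qquad\mbox{for $0<s\leq s_0(N)$.}$$
The three minima still add up to at least $33/8$. Integrating, we find that $w_1w_2w_3\lesssim s^{33/8}$ for $0<s\leq1$. As $m_i(Q)^2\lesssim w_i(r^2)$, this proves \eqref{eqpoint}.

Next we claim that
\begin{equation}\label{eqSk}
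S_k:=r^{N-q}\sum_{Q\in\DD_k}g(Q)^t\lesssim1.
\end{equation}
Let $\delta>0$ be a small constant to be fixed below. We call $Q\in\DD_k$ \emph{good} if each of the three functions vanishes on a subset of $5Q$ of measure at least $\delta|5Q|$, and \emph{bad} otherwise.

If $Q$ is good, then \eqref{eqmean} and Poincar\'e's inequality for $u_i^\alpha$ give
$$r^{N-q}\,m_i(Q)^t\lesssim r^{-q}\int_{5Q}(u_i^\alpha)^q\,dx\leq C(\delta)\int_{5Q}|\nabla (u_i^\alpha)|^q\,dx.$$
The cubes $5Q$ lie in $2Q_0$ and have bounded overlap, and $g(Q)^t\leq\sum_im_i(Q)^t$. So, by \eqref{eqsob}, the good cubes contribute at most $C(\delta)$ to $S_k$.

If $Q$ is bad, then for two of the indices $j$ the set $\{u_j>0\}\cap5Q$ has measure less than $\delta|5Q|$. Let $\widehat Q$ be the parent of $Q$, so that $5Q\subset3\widehat Q$. For those two indices, \eqref{eqmean} with exponent $1$ and Cauchy--Schwarz give $m_j(Q)\lesssim\delta^{1/2}m_j(\widehat Q)$. For the remaining index, $m_i(Q)\lesssim m_i(\widehat Q)$. Hence $g(Q)\lesssim\delta^{1/3}g(\widehat Q)$, and the bad cubes contribute at most $C\delta^{t/3}S_{k-1}$, with $C$ independent of $\delta$. For a suitable $\delta=\delta(N)$ we get $S_k\leq C+\frac12S_{k-1}$, and \eqref{eqSk} follows by induction.

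Combining \eqref{eqpoint} and \eqref{eqSk},
$$\sum_{Q\in\DD_k}r^{N-2}g(Q)\leq r^{q-2}\,S_k\,\max_{Q\in\DD_k}g(Q)^{1-t}\lesssim r^{q-2+\frac{11}8(1-t)}.$$
The exponent equals $-\frac3{20}+\frac{11}8\cdot\frac{23}{208}=\frac{17}{8320}$. This proves the Main Lemma, and with it Theorem \ref{teo1}(a).\qed

\subsection{The case of coefficients with small mean oscillation}

We now prove Theorem \ref{teo2}(a). For a constant $\Lambda$-elliptic matrix, the proof above gives \eqref{eqmain} with a constant $C_1=C_1(N,\Lambda)$. Indeed, one applies the two lemmas after a linear change of variables, and uses the Gaussian with covariance $sA$ in place of $\Gamma_s$. Fix $k_0\geq1$ such that $C_12^{-k_0\gamma_0}<2^{-k_0/500}$.

We claim that, if the mean oscillation of $A$ over $3Q_0$ is small enough, every admissible triple of subsolutions satisfies
\begin{equation}\label{eqstep}
\sum_{Q\in\DD_{k_0}}\ell(Q)^{N-2}g(Q)\leq2^{-k_0/500}\,\ell(Q_0)^{N-2}g(Q_0).
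\end{equation}
Suppose not. Then there are matrices $A^j$ with mean oscillation tending to zero, and triples $(u_i^j)$ violating \eqref{eqstep}. We normalize them so that $\ell(Q_0)=m_i(Q_0)=1$.

Along a subsequence, $A^j$ converges in $L^2(3Q_0)$ to a constant matrix. As in \cite{TV}, by Caccioppoli's inequality and Rellich's theorem, we may also assume that $u_i^j$ converges weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$ in the interior of $3Q_0$. The limit is an admissible triple for the constant matrix, with $g(Q_0)\leq1$. The numbers $g(Q)$, $Q\in\DD_{k_0}$, pass to the limit because $3Q\subset2Q_0$. This contradicts the choice of $k_0$.

Applying \eqref{eqstep} successively in the dyadic subcubes of $Q_0$, we obtain \eqref{eqmain} with exponent $1/500$ whenever $k_0$ divides $k$. The other values of $k$ cost only a constant factor, since $g(Q)\lesssim g(\widehat Q)$.\qed

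\subsection{The planar case $n=1$}

We start with Theorem \ref{teo1}(b). Let $\ell(Q_0)=1$, so that the poles are at distance at least $3/2$ from $Q_0$. We may assume that $k$ is large, and we put $r=2^{1-k}$. For $Q\in\DD_k$ with center $z_Q$, let $D_Q$ be the closed disc $B(z_Q,r)$, whose interior contains $2Q$. We only consider the squares which contribute to $H_k$. For these, every circle $\partial B(z_Q,\rho)$ with $r\leq\rho\leq3/2$ meets the three domains.

For a closed disc $D$, let $h_i^x(D)$ be the probability that Brownian motion started at $x\in\Omega_i$ reaches $D$ before leaving $\Omega_i$. Write $h_i(D)=h_i^{p_i}(D)$. (The probabilistic language is only a shorthand for the maximum principle.) Then
$$H_k\leq\sum_QP(Q)^{1/3},\qquad\mbox{where }P(Q)=h_1(D_Q)\,h_2(D_Q)\,h_3(D_Q).$$

Let $z=z_Q$, and let $\theta_i(\rho)$ be the angular measure of $\Omega_i\cap\partial B(z,\rho)$. We use the Carleman--Tsuji inequality \cite[Theorem III.67]{Tsu}. For $r\leq s$ and $4s\leq s'\leq3/2$, it bounds the probability of crossing the annulus $s<|x-z|<s'$ inside $\Omega_i$, in either direction, by
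$$C\exp\Bigl(-\pi\int_{2s}^{s'/2}\frac{d\rho}{\rho\,\theta_i(\rho)}\Bigr).$$
Since $\theta_i\leq2\pi$, this is $\lesssim(s/s')^{1/2}$. Since $\sum_i\pi/\theta_i\geq9/2$, we also get the classical bounds
\begin{equation}\label{eq92}
\prod_{i=1}^3\sup_{|x-z|\geq s'}h_i^x(B(z,s))\lesssim\Bigl(\frac s{s'}\Bigr)^{9/2},\qquad\prod_{i=1}^3h_i(B(z,s))\lesssim s^{9/2}.
\end{equation}
The second one holds for all $s\geq r$. In particular, $P(Q)\lesssim r^{9/2}$. We will show that very few squares come close to this bound.

\begin{lemma}\label{lemplane}
Given three of our squares, with centers at mutual distances at least $10r$, there are an index $i$ and two of the squares $Q\neq Q'$ such that, with $\rho=|z_Q-z_{Q'}|$,
\begin{equation}\label{eqtwo}
h_i(D_Q)\lesssim(r/\rho)^{1/2}\,h_i(D_{Q'})\quad\mbox{ and }\quad P(Q)\lesssim(r/\rho)^{1/2}\,r^{9/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that each pole $p_i$ could be joined in $\Omega_i$ to each of the three discs by a polygonal path avoiding the other two. Then the complete bipartite graph $K_{3,3}$ would be a minor of a planar graph, which is impossible. So, for some $i$ and some $Q$, every path in $\Omega_i$ from $p_i$ to $D_Q$ meets one of the other discs first. Hence, for one of the other squares $Q'$,
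$$h_i(D_Q)\leq2\,h_i(D_{Q'})\sup_{x\in D_{Q'}}h_i^x(D_Q)\lesssim\Bigl(\frac r\rho\Bigr)^{1/2}h_i(D_{Q'})\sup_{|x-z_Q|\geq\rho/2}h_i^x(D_Q).$$
In the last step we used that a path from $D_{Q'}$ to $D_Q$ must first reach $\partial B(z_{Q'},\rho/2)$. This gives the first estimate.

For the second one, note that $h_i(D_{Q'})\leq h_i(B(z_Q,2\rho))$. Also, for $j\neq i$,
$$h_j(D_Q)\leq h_j(B(z_Q,2\rho))\sup_{|x-z_Q|\geq\rho/2}h_j^x(D_Q).$$
Multiplying and applying \eqref{eq92}, we get $P(Q)\lesssim(r/\rho)^{1/2}\rho^{9/2}(r/\rho)^{9/2}$.
\end{proof}

We put two squares in the same \emph{class} if the numbers $\log_2h_i(D_Q)$ have the same integer parts for $i=1,2,3$. By the first estimate in \eqref{eqtwo}, if $C$ is large, no class contains three squares whose centers are at mutual distances at least $Cr$. So every class has a bounded number of elements.

For $T\geq2$ let $\mathcal S_T=\{Q:P(Q)\geq r^{9/2}/T\}$. By the second estimate in \eqref{eqtwo}, the centers of the squares of $\mathcal S_T$ lie in two discs of radius $R=CT^2r$, each centered at one of them. Let $B(z,R)$ be one of these discs, and put $L_i=h_i(B(z,2R))$. If $Q\in\mathcal S_T$ and $z_Q\in B(z,R)$, then by \eqref{eq92},
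$$1\geq\frac{h_i(D_Q)}{L_i}\geq\frac{P(Q)}{L_1L_2L_3}\gtrsim\frac1T\Bigl(\frac rR\Bigr)^{9/2}\approx T^{-10}.$$
Thus $\mathcal S_T$ meets $O(\log^3T)$ classes, and so $\#\mathcal S_T\lesssim\log^3T$. Taking $T=2^j$ and summing,
$$H_k\lesssim r^{3/2}\sum_{j\geq1}j^3\,2^{-j/3}\lesssim 2^{-3k/2}.$$

To prove Theorem \ref{teo2}(b), replace Brownian motion by the diffusion associated with $A$. Each annulus considered above is crossed by a continuum contained in the complement of $\Omega_i$. So the boundary estimates for solutions (see \cite[Chapter 6]{HKM}), iterated over dyadic annuli, bound the crossing probability by $C(s/s')^{\kappa_0}$, with $\kappa_0=\kappa_0(\Lambda)>0$. Therefore $P(Q)\lesssim r^{3\kappa_0}$, and the first estimate in \eqref{eqtwo} holds with $\kappa_0$ in place of $1/2$. The classes again have bounded cardinality, and $O((j+1)^2)$ of them contain squares with $2^{-j-1}<P(Q)\leq2^{-j}$. Summing over $j\geq3\kappa_0k-C$ gives $H_k\lesssim k^22^{-\kappa_0k}$.\qed

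\subsection{Proof of Corollary \ref{coro}}

No pole lies on $\partial\Omega_1$. So it is enough to consider $\xi\in Q_0$, where $4Q_0$ contains no pole. Let $\gamma$ be the exponent in Theorem \ref{teo1}, and fix $j$ with $2^{-j}\sqrt N<1/4$. If $\xi\in Q'\in\DD_{k+j}$, $Q'\subset Q\in\DD_k$ and $\ell(Q)/4\leq r\leq\ell(Q)/2$, then $Q'\subset B(\xi,r)\subset2Q$. If the asserted inequality fails for such $\xi$ and $r$, then
$$\omega_1(Q')\lesssim2^{k\eta/3}\bigl(\omega_1(2Q)\,\omega_2(2Q)\,\omega_3(2Q)\bigr)^{1/3}.$$
The cubes $Q'$ with this property have total $\omega_1$ measure $\lesssim2^{k(\eta/3-\gamma)}$. This is summable in $k$, and the Borel--Cantelli lemma applies.\qed

\section{Proof of Theorem \ref{teo3}}

In this section $N\geq3$, and $L$ is an integer which is large in terms of $N$ and $m$. Implicit constants may depend on $N$, $m$ and $L$, but not on $k$.

\subsection{The domains}

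Let $\ell_k=L^{-k}$. A \emph{$k$-cube} is a closed cube of the grid $\ell_k\mathbb Z^N$, and a \emph{$k$-face} is an $(N-1)$-dimensional face of a $k$-cube. We label the children of a $k$-cube $Q$ by $\{1,\dots,L\}^N$.

For each colour $i=1,\dots,m$ put $a_i=\lfloor L/3\rfloor+10i$. The \emph{node} of colour $i$ in $Q$ is the block of the $3^N$ children all of whose labels are within $1$ of $a_i$. For each face of $Q$, the corresponding \emph{arm} is the row of children, with $N-1$ labels equal to $a_i$, that runs from the node to this face. Arms of the same colour match across common faces. Since $N\geq3$, nodes and arms of different colours are separated by several children.

Let $J=m(3^N+NL)$ and $M=L^N-J$. For $k\geq1$ we construct disjoint compact sets $X_1^k,\dots,X_m^k$, which are unions of $k$-cubes, and a family of \emph{free} $k$-cubes not contained in them. The only free $0$-cube is $[0,1]^N$, and each free cube is a child of a free cube. The following properties will hold.
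\begin{itemize}
\item[(P1)] Every $k$-face contained in $\partial X_i^k$ is a face of a free $k$-cube.
\item[(P2)] Every free $(k-1)$-cube has exactly $M$ free children. They form a connected graph, two of them being adjacent if they share a face. For each $i$, one of them has a face in $\partial X_i^k$.
\item[(P3)] Two $k$-faces in $\partial X_i^k$ with opposite outer normals never have a common vertex.
\end{itemize}

Let $X_i^1$ be the node of colour $i$ in $[0,1]^N$. Suppose that generation $k$ has been built. For each colour $i$ and each free $k$-cube $Q$, choose an \emph{exit} face of $Q$ as follows. If $Q$ has a face in $\partial X_i^k$, choose such a face. Otherwise, choose a face shared with a free sibling which is closer, in the graph of (P2), to the cubes having such a face. Following the exits from $Q$ we arrive at a $k$-face in $\partial X_i^k$, which we call the \emph{root} of $Q$.

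To obtain $X_i^{k+1}$ we add to $X_i^k$, for every free $k$-cube $Q$, the node of $Q$, the arm towards its exit and, if the exit leads to a sibling, the matching arm of that sibling. The pieces with a given root $f$ form a tree $T_f$ of diameter $\lesssim\ell_k$. It is glued to $X_i^k$ along a single $(k+1)$-face, far from the boundary of $f$. Different trees are disjoint.

At most $J$ children of each free $k$-cube have been used. We discard further children until exactly $J$ are used or discarded, taking them among those whose labels are all multiples of $3$ in $[2L/3,L-2]$. There are enough of these if $L$ is large. The other $M$ children are declared free. The free $1$-cubes are chosen in the same way.

The discarded children are isolated, and they do not touch the nodes, the arms or the boundary of their parent. This gives (P1). It also gives (P2), since a path of children can go around an isolated cube, a node or an arm when $N\geq3$. Finally, near any point of a new tree, $X_i^{k+1}$ is either a box or a half-space with one arm standing on it. So (P3) is preserved.

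Let $\Omega_i=\bigcup_k\operatorname{int}X_i^k$. Let $K$ be the set of points which lie in a free $k$-cube for every $k$. The $\Omega_i$ are disjoint bounded domains which do not meet $K$. Every free cube contains a node of each colour, so $K\subset\partial\Omega_i$. Outside the free $k$-cubes $X_i^k$ is never modified, so (P1) gives $\partial\Omega_i\subset K$.

From now on we fix a colour, drop the index $i$, and write $\Sigma_k=\partial X^k$.

\subsection{Decomposition into layers}

At each grid vertex of $\Sigma_k$, let $\mathbf n$ be the sum of the distinct outer unit normals of the $k$-faces meeting there. Extend $\mathbf n$ multilinearly to each face. It is Lipschitz with constant $C(N)/\ell_k$, and by (P3) we have $\mathbf n\cdot e=1$ on any face with outer normal $e$. Hence, near each of its points $x$, the surface $\Sigma_k$ is a Lipschitz graph in the direction $\mathbf n(x)$. It follows that, for some $\ve=\ve(N)>0$, the map
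$$c_k(x,s)=x-s\,\mathbf n(x)$$
is bilipschitz from $\Sigma_k\times[0,2\ve\ell_k]$ onto a neighbourhood of $\Sigma_k$ in $X^k$. The constants depend only on $N$.

Define $R_k$ on $X^k$ by $R_k(c_k(x,s))=c_k(x,\ve\ell_k+s/2)$ on this collar, and as the identity elsewhere. Put $Y^k=R_k(X^k)$. Its distance to $\Sigma_k$ is at least $c(N)\ell_k$. So, for $L$ large, $R_{k+1}$ is the identity on $Y^k$. The compact sets $Y^k$ increase and exhaust $\Omega$.

For each root $f$, take a cube $B_f\subset X^k$ of side $3\ell_{k+1}$ whose top face lies in $f$ and is centered at the base of $T_f$. For $L$ large it misses $Y^k$. The set $B_f\cup T_f$ arises from $B_f$ by gluing boxes, one at a time, along $(N-1)$-discs in the boundary. Each such gluing can be absorbed by a piecewise linear homeomorphism supported near the disc \cite[Chapter 3]{RS}. So there is a piecewise linear homeomorphism $B_f\to B_f\cup T_f$ which fixes all faces of $B_f$ except the top one. Up to similarity only finitely many trees occur, so these maps can be taken uniformly bilipschitz. Extending them by the identity, we get a homeomorphism $G_k:X^k\to X^{k+1}$.

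For each $k$-face $f\subset\Sigma_k$, the set $G_k(f)$ is a union of $(k+1)$-faces, which we call the \emph{children} of $f$. All the descendants of $f$ lie within distance $C\ell_k$ of $f$. The map
$$\Theta_k(x,s)=R_{k+1}\bigl(G_k(c_k(x,\ve\ell_k-s))\bigr)$$
is a homeomorphism from $\Sigma_k\times[0,\ve\ell_k]$ onto the closure of $Y^{k+1}\setminus Y^k$. It is locally bilipschitz, uniformly in $k$, and
\begin{equation}\label{eqglue}
\Theta_k(x,0)=R_k(x),\qquad\Theta_k(x,\ve\ell_k)=R_{k+1}(G_k(x)).
\end{equation}

\subsection{A measure on the faces}

\begin{lemma}\label{lemcount}
If $f\subset\Sigma_k$ is a $k$-face and $j\geq k+2$, the number of $j$-faces descending from $f$ is comparable to $M^{j-k}$.
\end{lemma}

\begin{proof}
By (P1), each such descendant is a face of a free $j$-cube within distance $C\ell_k$ of $f$. There are $O(M^{j-k})$ such cubes.

For the lower bound, call a free $j$-cube \emph{pure} if its root, and all of its faces contained in $\Sigma_j$, descend from $f$. Let $Q$ be pure. Any face in $\Sigma_{j+1}$ of a free child of $Q$ lies either in a face of $Q$ contained in $\Sigma_j$, or on the tree attached to the root of $Q$. In both cases it descends from $f$. Since the root of a free cube is a face of itself or of a free sibling, all the free children of $Q$ are pure.

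Now take the free $k$-cube having $f$ as a face. Its child which touches $f$ and has the other $N-1$ labels equal to $\lfloor L/4\rfloor$ is free. The only face of this child in $\Sigma_{k+1}$ lies in $f$, so the child is pure. Hence there are at least $M^{j-k-2}$ pure $(j-1)$-cubes. The node of each of them carries a $j$-face descending from $f$.
\end{proof}

Divide the number in the lemma by $M^j$, and let $j\to\infty$ along a diagonal subsequence. We obtain masses $\sigma(f)\approx M^{-k}$ such that $\sigma(f)$ is the sum of the masses of the children of $f$. Let $\sigma_k$ be the measure on $\Sigma_k$ which spreads the mass $\sigma(f)$ uniformly over each $k$-face $f$. The measures $\sigma_k$ converge weakly to a measure $\mu$ on $K$, and so do their images $\widetilde\sigma_k$ under $R_k$.

Let $x\in K$. Only a bounded number of $k$-faces have descendants meeting $B(x,2\ell_k)$, so $\mu(B(x,\ell_k))\lesssim M^{-k}$. On the other hand, $x$ lies in a free $k$-cube, whose node has a face in $\Sigma_{k+1}$. So $\mu(B(x,C\ell_k))\gtrsim M^{-k}$. Thus $\mu$ is Ahlfors regular on $K$, of dimension $d=\log M/\log L$, and therefore
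\begin{equation}\label{eqmu}
C^{-1}\,\HH^d|_K\leq\mu\leq C\,\HH^d|_K.
\end{equation}

\subsection{The operator}

Fix a $k$-face $f\subset\Sigma_k$, and write $\tau=\ve\ell_k$ and $\beta_k=M^{-k}\ell_k^{1-N}$. Let $\rho_0$ be the density of $\sigma_k$ on $f$, and let $\rho_1$ be the density on $f$ of the pullback of $\sigma_{k+1}$ by $G_k$. Both are comparable to $\beta_k$, and they have the same integral.

There is a tangent field $Z$ on $f$ with $\dv Z=\rho_0-\rho_1$, with zero normal component on $\partial f$, and with $|Z|\lesssim\tau\beta_k$. Indeed, identify $f$ with $[0,\ell_k]^{N-1}$. Let $E_j$ be the average in the first $j$ variables, with $E_0$ the identity. Then we can take
$$Z_j=\int_0^{x_j}(E_{j-1}-E_j)(\rho_0-\rho_1)\,dx_j.$$
On $f\times[0,\tau]$ consider the divergence free field
$$V(x,s)=\Bigl(\frac{Z(x)}\tau,\;\Bigl(1-\frac s\tau\Bigr)\rho_0(x)+\frac s\tau\,\rho_1(x)\Bigr).$$

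Let $t_k=M^{-k}\ell_k^{2-N}$, which decreases geometrically to $0$. We define $F$ and $u$ in the $k$-th layer by
$$F\circ\Theta_k=\frac{D\Theta_k\,V}{|\det D\Theta_k|},\qquad u(\Theta_k(x,s))=t_k-\frac s\tau\,(t_k-t_{k+1}).$$
In $Y^1$ we set $F=0$ and $u=t_1$. By \eqref{eqglue}, $u$ is locally Lipschitz in $\Omega$. Since $(t_k-t_{k+1})/\tau\approx\beta_k$, almost everywhere in the $k$-th layer we have
\begin{equation}\label{eqangle}
|F|\lesssim\beta_k,\qquad|\nabla u|\lesssim\beta_k,\qquad-F\cdot\nabla u\approx\beta_k^2.
\end{equation}
In the layers we define
$$A=\frac{F\otimes F}{-F\cdot\nabla u}+I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}.$$
This matrix is symmetric, it satisfies $A\nabla u=-F$, and it is uniformly elliptic by \eqref{eqangle}. We do this for each colour, and we set $A=I$ at all the remaining points. There is no conflict, because the domains are disjoint.

It remains to identify the elliptic measure. The energy of $u$ in the $k$-th layer is $O(t_k)$, and $(u-t_k)^+$ has compact support in $\Omega$. Hence $u\in W_0^{1,2}(\Omega)$. Let $\vphi$ be Lipschitz. By \eqref{eqglue} and the divergence theorem for $V$, the integral of $F\cdot\nabla\vphi$ over the $k$-th layer equals $\int\vphi\,d\widetilde\sigma_{k+1}-\int\vphi\,d\widetilde\sigma_k$. Summing over $k$,
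\begin{equation}\label{eqflux}
\int_\Omega A\nabla u\cdot\nabla\vphi\,dx=\int\vphi\,d\widetilde\sigma_1-\int\vphi\,d\mu.
\end{equation}
In particular, $\int_\Omega A\nabla u\cdot\nabla\psi=\int\psi\,d\widetilde\sigma_1$ for all $\psi\in C_c^\infty(\Omega)$. The measure $\widetilde\sigma_1$ has bounded density on the Lipschitz surface $\partial Y^1$, so this extends to all $\psi\in W_0^{1,2}(\Omega)$.

Take $\psi=h-\vphi$, where $h(y)=\int\vphi\,d\omega^y$ is the solution with boundary values $\vphi$. As $u\in W^{1,2}_0(\Omega)$, we have $\int_\Omega A\nabla u\cdot\nabla h=0$. Together with \eqref{eqflux}, this gives $\int h\,d\widetilde\sigma_1=\int\vphi\,d\mu$. That is,
$$\mu=\int\omega^y\,d\widetilde\sigma_1(y).$$
Since $\widetilde\sigma_1$ has compact support in $\Omega$, Harnack's inequality shows that $\mu$ is comparable to $\omega^p$, for any fixed pole $p\in\Omega$. By \eqref{eqmu}, the proof of Theorem \ref{teo3} is complete.\qed

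\end{document}
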